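# Automorphisms of Blowups in Higher Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be obtained from a complex projective manifold $X_0$ of dimension $n$ by blowing up smooth centers, and let $f$ be an automorphism of $X$ with positive entropy. We prove that if $n$ is odd, or if $n\ge 8$, then some iterate of $f$ either descends to $X_0$ or preserves a fibration. In these dimensions, therefore, every positive entropy automorphism of a blowup of ${\bf P}^n$ has an imprimitive iterate. This was known for $n=3$, and it is false for $n=2$. For $n=4$ and $n=6$ we determine the form of all the dynamical degrees of a possible exception.

## §0. Introduction

Let $X_0$ be a complex projective manifold of dimension $n$. By a *blowup* of $X_0$ we mean a manifold $X$ together with a sequence
$$X=X_N\to X_{N-1}\to\cdots\to X_0,$$
where each arrow blows up a connected submanifold of codimension at least 2. If $f$ is an automorphism of $X$, its $p$th dynamical degree $\delta_p(f)$ is the spectral radius of $f^*$ on $H^{p,p}(X)$, and $\delta(f):=\delta_1(f)$ is its degree complexity. By the theorems of Gromov and Yomdin, $f$ has positive entropy exactly when $\delta(f)>1$.

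We say that $f$ *preserves a fibration*, or is imprimitive, if $\phi\circ f=f_B\circ\phi$ for a dominant rational map $\phi:X\dashrightarrow B$ with $0<\dim B<n$ and a birational map $f_B$ of $B$. We call $f$ *strongly primitive* if no positive iterate preserves a fibration. The subject of this paper is whether blowing up can create such automorphisms.

**Theorem 1.** *Suppose that $n$ is odd or that $n\ge8$. If $f$ is a strongly primitive automorphism of a blowup of $X_0$ and $\delta(f)>1$, then an iterate of $f$ descends to an automorphism of $X_0$. In particular, no blowup of ${\bf P}^n$ has a strongly primitive automorphism of positive entropy.*

**Theorem 2.** *In any dimension, let $f$ be a strongly primitive automorphism of a blowup of $X_0$ with $\delta(f)>1$, and suppose that no iterate of $f$ descends to $X_0$. Then $n\in\{2,4,6\}$,
$$\delta_p(f)=\delta(f)^{\min(p,n-p)}\qquad(0\le p\le n),$$
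and a power of $\delta(f)$ is a Salem number or a quadratic unit. If $n=6$, then some center $Z\subset X_i$ has codimension 2, and $K_Z$ is not numerically the restriction of a class on $X_i$.*

Blowing up is the standard tool for computing degree growth. Bedford and Truong [BT] found the degree complexity of matrix inversion composed with Hadamard inversion by blowing up projective space along smooth centers and studying the action on the Picard group. The best outcome of such a procedure is that the map becomes an automorphism. In the plane this can happen with positive entropy, as was shown by Bedford and Kim [BK] and by McMullen [M], and the resulting automorphisms are strongly primitive.

Bedford asked whether a blowup of ${\bf P}^3$ can have an automorphism of positive entropy. Truong [T1], [T2] and Bayraktar and Cantat [BC] found obstructions, in dimension 3 and higher, under hypotheses on the centers. The closest earlier result is due to Lesieutre [L]: if a threefold has no automorphism of positive entropy, then every positive entropy automorphism of a blowup of it is imprimitive. Lesieutre's conclusion concerns $f$ itself, while ours concerns an iterate. His proof uses the geometry of ruled surfaces and is specific to dimension 3.

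Theorem 1 makes no hypothesis on $X_0$ or on the centers. It is a statement about blowups rather than about rational manifolds, since there are rational manifolds with primitive automorphisms of positive entropy in dimension 3 [OT] and in every even dimension [O]. We do not decide here whether exceptions exist in dimensions 4 and 6.

Our approach is to show that one non-periodic exceptional divisor $E$ forces the intersection form to be, on a large subspace, a power of a quadratic form. This resembles the Fujiki relation for hyperkähler manifolds. We then show that such a form is incompatible with the Chern classes of a smooth blowup. The reduction to a non-periodic divisor follows [L]. The use of nef eigenvectors, of the invariance of the intersection form, and of the Hodge–Riemann relations goes back to [T1], [BC] and [DS], respectively.

The paper is arranged as follows. In §§1–3 we construct the quadratic form, and in §4 we deduce that $n$ is even. In §5 we prove a Hodge–Riemann inequality for a certain nef class. We use it in §6 to show that, when $n\ge8$, the normal bundle of the center has $c_1=0$. In §7 we show that $c_1=0$ is impossible when $n\ge6$.

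## §1. Basic properties of $E$ and $\ell$

Let $Y$ be a projective manifold of dimension $n$, and let $N^1(Y)$ be the space of real divisor classes modulo numerical equivalence. A class $\gamma\in H^{p,p}(Y,{\bf R})$ defines a polynomial on $N^1(Y)$:
$$\langle\gamma\rangle(D)={\gamma\cdot D^{n-p}\over(n-p)!}.$$
Its derivative in the direction $w\in N^1(Y)$ is
$$\partial_w\langle\gamma\rangle=\langle w\gamma\rangle.\tag{1.1}$$
An automorphism $g$ acts on polynomials by $gF=F\circ(g^{-1})^*$, so that $g\langle\gamma\rangle=\langle g^*\gamma\rangle$.

We fix norms on all finite-dimensional spaces. For polynomials of bounded degree, $\|FF'\|$ is comparable to $\|F\|\,\|F'\|$. The letter $C$ denotes positive constants independent of the parameters $m$ and $\epsilon$, and $H$ denotes an ample class.

Let $\pi:Y\to Y'$ be the blowup of a connected submanifold $Z$ of codimension $d\ge2$, with exceptional divisor $E$. Let $\ell$ be the linear form on $N^1(Y)$ given by intersection with a line in a fiber of $E\to Z$. Then
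$$\ell(E)=-1,\qquad \ell(K_Y)=1-d,\qquad\ker\ell=\pi^*N^1(Y').$$
Since the lines cover $E$, we have $\ell(G)\ge0$ for every prime divisor $G\ne E$. If $A\in\ker\ell$, then $E^{i+1}\cdot A^{n-1-i}=0$ for $i<d-1$, because $\dim Z=n-d$. Thus
$$\ell^{d-1}\text{ divides the nonzero polynomial }\langle E\rangle.\tag{1.2}$$

**Proposition 1.1.** *Let $f$ be an automorphism of a blowup of $X_0$, no iterate of which descends to $X_0$. Then for some step $Y=X_i\to Y'=X_{i-1}$, an iterate of $f$ descends to an automorphism $g$ of $Y$ under which both $\ell$ and the class of $E$ have infinite orbits.*

*Proof.* A curve is contracted by $\pi$ exactly when its class is proportional to $\ell$. So an automorphism of $Y$ which fixes $\ell$ permutes the fibers of $\pi$ and descends to $Y'$. We pass to iterates and descend for as long as $\ell$ has a finite orbit. By hypothesis we stop before reaching $X_0$.

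If the class of $E$ had a finite orbit, an iterate of $g$ would permute the finitely many linear factors of $\langle E\rangle$. By (1.2), $\ell$ would then have a finite orbit too. $\square$

From here until the end of §7, we assume that $Y$ and $g$ are as in Proposition 1.1, that $g$ is strongly primitive, and that $\delta(g)>1$. Replacing $g$ by an iterate, we also assume that $g^*$ is the identity modulo 3 on the lattice of integral classes in $N^1(Y)$.

We write $\gamma_m=(g^m)^*\gamma$ for a class $\gamma$, and we put $\ell_m=g^m\ell$. Thus the $E_m$ are distinct prime divisors, and $\ell_m$ is the class of a line in a fiber of $E_m$. "Invariant" means $g$-invariant.

**Proposition 1.2.**

*(a) $\ell_m(E_m)=-1$, and $\ell_m(E_{m'})\ge2$ for $m\ne m'$.*

*(b) A polynomial with rational coefficients and bounded orbit is invariant.*

*(c) A nonzero invariant polynomial is not divisible by $\ell$.*

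*Proof.* For $m\ne m'$ the integer $\ell_m(E_{m'})$ is nonnegative and congruent to $-1$ modulo 3, which gives (a).

In (b) the orbit lies in a lattice, so it is finite. On the integral polynomials in its span, $g$ acts by a matrix of finite order which is the identity modulo 3. By Minkowski's lemma this matrix is the identity.

In (c) the polynomial would be divisible by all the $\ell_m$, and no two of these are proportional. $\square$

## §2. Growth of $\ell_m$

We use three known facts.

(i) [BDPP, Theorem 2.2] A class in $N^1(Y)$ which is not pseudo-effective is negative on some irreducible curve that moves in a family covering $Y$.

(ii) (Miyaoka–Mori; see [Ko, II.5.8].) Let $L$ be a nef real class, and let $\Gamma$ be an irreducible curve with $K_Y\cdot\Gamma<0$. Through every point of $\Gamma$ there is a rational curve $\Gamma'$ with
$$L\cdot\Gamma'\le 2n\,{L\cdot\Gamma\over-K_Y\cdot\Gamma}.$$

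(iii) (Campana, Kollár–Miyaoka–Mori; see [Ko, IV.3.10, IV.3.13, IV.4.16].) Take finitely many covering families of rational curves, each closed in the Chow variety. There is a dominant rational map $Y\dashrightarrow B$ whose general fibers are compact, irreducible, and equal to the classes of points joined by chains of members. If $B$ is a point, then $Y$ is rationally connected, and the components of the members span the space of curve classes.

**Proposition 2.1.** *$Y$ is rationally connected, and no nonzero nef class is annihilated by all the $\ell_m$.*

*Proof.* The nef classes annihilated by all the $\ell_m$ form an invariant convex cone ${\cal F}$. Choose $D$ in its relative interior, allowing $D=0$. A curve of $D$-degree zero has degree zero on all of ${\cal F}$, so $g$ permutes such curves.

By Proposition 1.2(a), the form $\mu=\ell_0+\ell_1$ is nonnegative on every effective divisor. Also $\mu(K_Y)\le-2$. Put $a=\mu(H)>0$. For $\epsilon>0$ we have $\mu(D+\epsilon H+\epsilon aK_Y)<0$, so this class is not pseudo-effective. By (i) there is a covering family of curves $\Gamma$ with
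$$(D+\epsilon H)\cdot\Gamma<\epsilon a\,(-K_Y\cdot\Gamma).$$
By (ii), a general point of $Y$ lies on a rational curve $\Gamma'$ with $(D+\epsilon H)\cdot\Gamma'\le2na\epsilon$. Hence
$$H\cdot\Gamma'\le2na,\qquad D\cdot\Gamma'\le2na\epsilon.$$
The first bound leaves finitely many numerical classes. For small $\epsilon$ the second then gives $D\cdot\Gamma'=0$. So there is a covering family of rational curves of $D$-degree zero.

Among the finite collections of such families, choose one for which $\dim B$ in (iii) is minimal. Then $\dim B<n$. Adding the images of these families under $g$ cannot enlarge the general fiber, so $g$ permutes the general fibers. Since $g$ is strongly primitive, $B$ is a point.

Thus $Y$ is rationally connected. As $D$ is nef, it vanishes on all components of the members, so $D=0$. Therefore ${\cal F}=0$. $\square$

It follows that $Pic(Y)$ is finitely generated and that $H^2(Y,{\bf R})=N^1(Y)$.

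**Proposition 2.2.** *On $N^1(Y)$ we have $\|(g^m)^*\|\le C\|\ell_{-m}\|$ for all $m\in{\bf Z}$.*

*Proof.* Choose $s$ so that $\ell_0,\dots,\ell_s$ span the same space as all the $\ell_m$. By Proposition 2.1, their sum is positive on every nonzero nef class. Hence
$$\|H_m\|\le C\sum_{i=0}^s\ell_i(H_m)=C\,\ell_{-m}\Big(\sum_{i=0}^sH_{-i}\Big)\le C\|\ell_{-m}\|.$$
Since $g^*$ preserves the nef cone and $H$ is interior to it, $\|(g^m)^*\|\le C\|H_m\|$. $\square$

## §3. Construction of $V$

By (1.2) we may write $\langle E\rangle=\ell P_1$, where $P_1$ has rational coefficients and is positive on ample classes.

**Proposition 3.1.** *$P_1$ is invariant, and $Z$ has codimension 2.*

*Proof.* We have $\langle E_m\rangle=\ell_m\cdot g^mP_1$. By Proposition 2.2,
$$\|\ell_m\|\,\|g^mP_1\|\le C\|E_m\|\le C\|\ell_{-m}\|.$$
Multiplying the inequalities for $m$ and $-m$ gives $\|g^mP_1\|\,\|g^{-m}P_1\|\le C$. Each factor is bounded below, since the orbit of $P_1$ consists of nonzero points of a lattice. So the orbit is bounded, and $P_1$ is invariant by Proposition 1.2(b). By Proposition 1.2(c), $\ell$ does not divide $P_1$, so (1.2) gives $d=2$. $\square$

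Let $V\subset N^1(Y)$ be the span of the $E_m$. Since $\langle E_m\rangle=\ell_mP_1$, there is an invariant bilinear pairing $b:V\times N^1(Y)\to{\bf R}$ such that
$$\langle v\rangle=b(v,\cdot)\,P_1\quad(v\in V),\qquad b(E_m,\cdot)=\ell_m.\tag{3.1}$$

**Proposition 3.2.** *We have $\dim V\ge3$, and $b$ is symmetric on $V$, of signature $(1,\dim V-1)$. There is a component ${\cal C}$ of $\{v\in V: v\ne0,\ b(v,v)\ge0\}$ such that $b(v,D)>0$ for all $v\in{\cal C}$ and all ample $D$.*

*Proof.* The matrix $(\ell_i(E_j))_{0\le i,j\le2}$ has diagonal entries $-1$, and its other entries are at least 2. Its determinant is therefore positive, and $\dim V\ge3$.

Differentiating (3.1) gives
$$\langle vw\rangle=b(v,w)P_1+b(v,\cdot)\,\partial_wP_1.$$
For ample $D$, put
$$V_D=\{v\in V:b(v,D)=0\}=\{v\in V:v\cdot D^{n-1}=0\}.$$
For $v,w\in V_D$ we get $b(v,w)P_1(D)=\langle vw\rangle(D)$. By the Hodge index theorem, $b$ is symmetric and negative definite on the hyperplane $V_D$.

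In particular $b(v,\cdot)\ne0$ for $v\ne0$. So $D\mapsto b(\cdot,D)$ maps $N^1(Y)$ onto $V^*$, and the $V_D$ form an open family of hyperplanes. Since $\dim V\ge3$, the pairs $(v,w)$ lying in a common $V_D$ contain an open subset of $V\times V$. Hence $b$ is symmetric on $V$.

The signature follows from $b(E_0+E_1,E_0+E_1)\ge2$. Finally, $b(\cdot,D)$ has no zero on the two components of $\{v\ne0,\ b(v,v)\ge0\}$, and the ample cone is connected. This gives ${\cal C}$. $\square$

**Proposition 3.3.** *There are invariant homogeneous polynomials $P_0=\langle1\rangle,P_1,P_2,\dots$ with rational coefficients, where $P_i$ has degree $n-2i$ or is zero, such that*
$$\partial_vP_i=b(v,\cdot)\,P_{i+1}\qquad(v\in V).\tag{3.2}$$

*Proof.* The case $i=0$ is (3.1). Suppose (3.2) holds for $i-1$. The equality of mixed partial derivatives and the symmetry of $b$ give
$$b(v,\cdot)\,\partial_wP_i=b(w,\cdot)\,\partial_vP_i\qquad(v,w\in V).$$
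For independent $v$ and $w$ the two linear forms are coprime. This gives (3.2) with $P_{i+1}$ independent of $v$. Rationality and invariance pass from $P_i$ to $P_{i+1}$. $\square$

We have $\partial_E\ell=-1$ and $\partial_EP_i=\ell P_{i+1}$. By induction, the derivatives $\partial_E^jP_i$ of odd order vanish on $\ker\ell$. From (1.1) we also obtain
$$\langle E^2\rangle=\ell^2P_2-P_1,\tag{3.3}$$
and, on $\ker\ell$,
$$\langle E^3\rangle=0,\qquad\langle E^4\rangle=3P_2,\qquad\langle E^5\rangle=0,\qquad\langle E^6\rangle=-15P_3.\tag{3.4}$$

## §4. Construction of $\theta_\pm$

By Proposition 2.2 and (3.1),
$$\|(g^m)^*\|\le C\|\ell_{-m}\|\le C\|E_{-m}\|.\tag{4.1}$$
Since $\delta(g)>1$, the isometry $g^*|_V$ has an eigenvalue off the unit circle. It preserves ${\cal C}$. Hence it has simple eigenvalues $\lambda>1$ and $\lambda^{-1}$ with isotropic eigenvectors, and $b$ is negative definite on the orthogonal complement of these. We write
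$$E=\theta_++\theta_-+u,\qquad g^*\theta_\pm=\lambda^{\pm1}\theta_\pm,$$
where $u$ lies in this complement. The orbit of $u$ is bounded, so $\|E_m\|\le C\lambda^{|m|}$.

On the other hand, $\|(g^m)^*\|\ge\lambda^{|m|}/C$. By (4.1), the classes $\theta_\pm$ are nonzero, and $\|\ell_m\|$ and $\|(g^m)^*\|$ are both comparable to $\lambda^{|m|}$. In particular $\delta(g)=\lambda$.

**Proposition 4.1.**

*(a) On $H^{p,p}(Y)$ we have $\|(g^m)^*\|\le C\lambda^{\min(p,n-p)|m|}$.*

*(b) Let $F$ be a polynomial with rational coefficients which is divisible by $\ell^a$. If $\|g^mF\|\le C\lambda^{a|m|}$ for all $m$, then $F/\ell^a$ is invariant.*

*Proof.* Let $\omega$ be a Kähler form in the class $H$. If $\beta$ is a closed real $(p,p)$-form, then $C\omega^p\pm\beta$ are positive for large $C$. So $(g^m)^*\beta$ is a difference of closed positive forms of mass at most $C\,H_m^p\cdot H^{n-p}\le C\lambda^{p|m|}$. Together with Poincaré duality this gives (a).

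In (b) the orbit of $F/\ell^a$ is bounded, and Proposition 1.2(b) applies. $\square$

**Proposition 4.2.** *The classes $\theta_\pm$ are nef, and $\theta:=\theta_++\theta_-$ satisfies $\theta^n>0$.*

*Proof.* The ideal ${\cal I}=\sum_m{\cal O}_Y(-E_m)$ is invariant and is generated by finitely many of its terms. So there is an $s$ such that any $s+1$ consecutive terms generate it. Let $\sigma:\tilde Y\to Y$ be the blowup of ${\cal I}$, with ${\cal I}{\cal O}_{\tilde Y}={\cal O}(-F)$. The divisors $\sigma^*E_m-F$ are effective, and no $s+1$ consecutive ones have a common point.

Thus for any irreducible curve $\Gamma\subset\tilde Y$ we have $\sigma^*E_m\cdot\Gamma\ge F\cdot\Gamma$ for infinitely many $m$ of each sign. Dividing by $\lambda^{|m|}$ shows that $\sigma^*\theta_\pm\cdot\Gamma\ge0$. So the $\theta_\pm$ are nef. It follows that they lie in ${\cal C}$, and that $\tau:=b(\theta_+,\theta_-)>0$.

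Since $Pic(Y)$ is finitely generated, there is a nonconstant rational function $h$ whose divisor is supported on the $E_m$. The functions $h\circ g^m$, $m\in{\bf Z}$, generate an invariant subfield of ${\bf C}(Y)$. By primitivity it has transcendence degree $n$. Choose $n$ algebraically independent ones. The sum of their polar divisors is a big class $v\in V$.

The class $\theta$ is interior to ${\cal C}$, so $C\theta-v\in{\cal C}$ for large $C$. Hence for every ample $D$,
$$H\cdot D^{n-1}\le C\,v\cdot D^{n-1}\le C'\,\theta\cdot D^{n-1}.$$
Take $D=\theta+\epsilon H$. The right side is at most $C'D^n$. By the Khovanskii–Teissier inequality, the left side is at least $(H^n)^{1/n}(D^n)^{(n-1)/n}$. So $D^n$ is bounded away from zero, and we let $\epsilon\to0$. $\square$

**Proposition 4.3.** *The dimension $n=2k$ is even, and $\delta_p(g)=\lambda^{\min(p,n-p)}$.*

*Proof.* The number $\theta_+^a\theta_-^{n-a}$ is invariant, but $g^*$ multiplies it by $\lambda^{2a-n}$. So it vanishes unless $2a=n$. Since $\theta^n>0$, we get $n=2k$ and $\theta_+^k\theta_-^k>0$.

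For $p\le k$, the class $\theta_+^p$ is a nonzero eigenvector with eigenvalue $\lambda^p$, and $\theta_+^k\theta_-^{k-p}\in H^{n-p,n-p}$ is another. Proposition 4.1(a) gives the matching upper bounds. $\square$

We put $\ell_\pm=b(\theta_\pm,\cdot)$. Then (3.2) gives
$$\langle\theta_\pm^i\rangle=\ell_\pm^iP_i,\qquad\ell_m(\theta)=\tau(\lambda^m+\lambda^{-m}).\tag{4.2}$$
So for $i\le k$ the polynomial $P_i$ is nonnegative on nef classes, and $P_i(\theta)>0$.

## §5. A Hodge–Riemann inequality for $\theta$

In this section $n=2k\ge4$. The class $\theta$ need not be ample, so we approximate it by $D_\epsilon=\theta+\epsilon H$, $0<\epsilon\le1$.

Let $\|\gamma\|_\epsilon$ be the $L^2$ norm of the harmonic representative of $\gamma$ for a Kähler metric in the class $D_\epsilon$. By the Hodge–Riemann relations it does not depend on the choice of metric. For $w\in N^1(Y)$, the quantity $\|w\|_\epsilon^2$ is comparable, with constants depending only on $n$, to
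$$2\,{(w\cdot D_\epsilon^{n-1})^2\over D_\epsilon^n}-w^2\cdot D_\epsilon^{n-2}.\tag{5.1}$$

Let ${\cal N}$ be the non-Kähler locus of the big class $\theta$, and put $U=Y-{\cal N}$. By [Bo, Theorem 3.17], ${\cal N}$ is a proper subvariety, and $\theta$ contains a Kähler current which is smooth on $U$ and whose potential tends to $-\infty$ along ${\cal N}$.

The classes $g^*\theta-\lambda^{-1}\theta$ and $\lambda\theta-g^*\theta$ are nef, so ${\cal N}$ is invariant. Let $G_1,\dots,G_t$ be its components of codimension 1. They span the kernel of $H^2(Y,{\bf R})\to H^2(U,{\bf R})$. They are periodic, so comparing eigenvalues gives
$$\ell_\pm(G_i)=0,\qquad G_i\cdot\theta^{n-1}=0.\tag{5.2}$$

**Proposition 5.1.**

*(a) The restriction to $H^*(U,{\bf R})$ satisfies $\|\gamma|_U\|\le C\|\gamma\|_\epsilon$.*

*(b) If $\gamma\in H^{2,2}(Y,{\bf R})$ and $\gamma|_U=0$, then $\|\gamma_m\|\le C\lambda^{|m|}$.*

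*Proof.* (a) Choose closed forms, supported in a compact set $\Omega\subset U$, which represent a basis of $H^*_c(U)$. Write the Kähler current as $T=\alpha+dd^c\psi$ with $\alpha$ smooth, and choose a Kähler form $\alpha+\epsilon\omega+dd^c\varphi_\epsilon$.

Replace $\varphi_\epsilon$ by the regularized maximum of $\varphi_\epsilon$ and $\psi+c_\epsilon$, with $c_\epsilon$ large. This gives a Kähler metric in the class $D_\epsilon$ which equals $T+\epsilon\omega$ on $\Omega$. For these metrics our forms have $L^2$ norms bounded independently of $\epsilon$. Now (a) follows from the Cauchy–Schwarz inequality and Poincaré duality on $U$.

(b) By [D, Corollaire 8.2.8], $\gamma$ is a sum of Gysin images from desingularizations of the components of ${\cal N}$. So it is a combination of classes of codimension 2 components, which are periodic, and classes $\iota_*\kappa$, where $\iota:\tilde G\to G$ desingularizes some $G=G_i$ and $\kappa$ is a Kähler class on $\tilde G$.

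Since $\iota^*H$ is big, $C\iota^*H-\kappa$ is pseudo-effective for large $C$. Hence $(\iota_*\kappa)_m$ is the class of a closed positive current of mass at most $C\,((g^m)^*G)\cdot H_m\cdot H^{n-2}$. This is $O(\lambda^{|m|})$ because $G$ is periodic. $\square$

Let $\Pi$ be the span of $\theta_\pm$, and put $\Pi'=\ker\ell_+\cap\ker\ell_-$. Then $N^1(Y)=\Pi\oplus\Pi'$, and both summands are invariant.

**Proposition 5.2.**

*(a) Every eigenvalue of $g^*$ on $\Pi'$ has modulus strictly between $\lambda^{-1}$ and $\lambda$. In particular, $\lambda^{-m}H_m$ tends to a multiple of $\theta_+$ as $m\to+\infty$.*

*(b) If $F$ is an invariant homogeneous polynomial of even degree $2a$, then $F(\alpha\theta_++\beta\theta_-)=F(\theta)(\alpha\beta)^a$. The differential of $F$ at $\theta$ is a multiple of $w\mapsto w\cdot\theta^{n-1}$, and it is zero if $F(\theta)=0$.*

*Proof.* (a) Let $w\in\Pi'$ be a real class in the sum of the eigenspaces of modulus $\lambda$. Expand $w\cdot\theta^{n-1}$ and $w^2\cdot\theta^{n-2}$. Comparing eigenvalues, only the terms $w\,\theta_+^{k-1}\theta_-^k$ and $w^2\theta_+^{k-2}\theta_-^k$ can be nonzero. These vanish too, because $\langle\theta_-^k\rangle=\ell_-^kP_k$, where $P_k$ is constant, and $\ell_-(w)=0$.

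By (5.1), $\|w\|_\epsilon\to0$. By Proposition 5.1(a), $w$ is a combination of the $G_i$. So it is periodic, and hence zero. The modulus $\lambda^{-1}$ is treated in the same way, and Proposition 4.1(a) excludes the moduli outside $[\lambda^{-1},\lambda]$.

(b) The formula on $\Pi$ follows from invariance. For $w\in\Pi'$, the polynomial $\partial_wF(\alpha\theta_++\beta\theta_-)$ has odd degree. Each of its coefficients is a linear form in $w$ which $g$ multiplies by an odd power of $\lambda$. By (a), these forms vanish.

So the differential of $F$ at $\theta$ vanishes on $\Pi'$ and takes the value $aF(\theta)$ on both $\theta_+$ and $\theta_-$. The same holds for $P_0$, which gives (b). $\square$

**Proposition 5.3.** *Let $\gamma\in H^{2,2}(Y,{\bf R})$ satisfy*
$$\gamma\cdot\theta^{n-3}=0,\qquad|\gamma\cdot G_i\cdot D_\epsilon^{n-3}|\le C\,G_i\cdot D_\epsilon^{n-1}\quad(1\le i\le t).\tag{5.3}$$
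*Then $\gamma^2\cdot\theta^{n-4}\ge0$, and equality implies $\gamma|_U=0$.*

*Proof.* We first show that
$$|\gamma\cdot w\cdot D_\epsilon^{n-3}|\le C\epsilon\qquad\text{for }w\in N^1(Y),\ \|w\|_\epsilon\le1.\tag{5.4}$$
By Proposition 5.1(a), we may write $w=w'+\sum a_iG_i$ with $\|w'\|\le C$. Then $\|\sum a_iG_i\|_\epsilon\le C$. Put
$$v=\sum|a_i|G_i,\qquad s=v\cdot D_\epsilon^{n-1}.$$
Distinct $G_i$ intersect properly, so $v^2\cdot D_\epsilon^{n-2}\ge(\sum a_iG_i)^2\cdot D_\epsilon^{n-2}\ge-C$. By (5.1), $\|v\|_\epsilon\le C(1+s)$. Hence $v\cdot H\cdot D_\epsilon^{n-2}\le C(1+s)$.

By (5.2), $G_i\cdot D_\epsilon^{n-1}$ is a polynomial in $\epsilon$ with nonnegative coefficients and no constant term. So it is at most $\epsilon$ times its derivative, and
$$s\le(n-1)\,\epsilon\,v\cdot H\cdot D_\epsilon^{n-2}\le C\epsilon(1+s).$$
Thus $s\le C\epsilon$ for small $\epsilon$. The first condition in (5.3) bounds the contribution of $w'$ to (5.4), and the second bounds that of $\sum a_iG_i$. This proves (5.4).

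Now take the Lefschetz decomposition $\gamma=\gamma'_\epsilon+D_\epsilon w_\epsilon$, where $\gamma'_\epsilon\cdot D_\epsilon^{n-3}=0$. Then $\gamma\cdot w\cdot D_\epsilon^{n-3}=w_\epsilon\cdot w\cdot D_\epsilon^{n-2}$ for all $w$. So (5.4) and the Hodge–Riemann relations in degree 2 give $\|w_\epsilon\|_\epsilon\to0$. The relations in degree 4 then give
$$\gamma^2\cdot D_\epsilon^{n-4}=(n-4)!\,\|\gamma'_\epsilon\|_\epsilon^2+o(1)=(n-4)!\,\|\gamma\|_\epsilon^2+o(1).$$
We let $\epsilon\to0$ and apply Proposition 5.1(a). $\square$

## §6. The first Chern class of the normal bundle

In this section $n=2k\ge8$. Let $j:E\to Y$ be the inclusion and $\rho:E\to Z$ the projection. Put $e=E|_E$. Let $x$ and $c_2$ be the Chern classes of the normal bundle of $Z$, with real coefficients; we use the same letters for their pullbacks to $E$. We will show that $x=0$.

We have $e^2-xe+c_2=0$, $\rho_*1=0$, and $\rho_*e^{i+1}=-\sigma_i$, where
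$$\sigma_0=1,\qquad\sigma_1=x,\qquad\sigma_2=x^2-c_2,\qquad\sigma_3=x^3-2xc_2.$$
A class $A\in\ker\ell$ comes from $Y'$, and so it restricts to $Z$. For a class $\beta$ on $Z$ of complementary codimension $a$, let $[\beta]$ be the polynomial $A\mapsto\int_Z\beta A^a/a!$ on $\ker\ell$. By (1.1), a class $\eta$ on $E$ satisfies
$$\partial_E^i\langle j_*\eta\rangle=[\rho_*(\eta e^i)]\qquad\text{on }\ker\ell.\tag{6.1}$$
Taking $\eta=1$ and using (3.4), we find
$$[x]=0,\qquad[\sigma_2]=-3P_2,\qquad[\sigma_3]=0.\tag{6.2}$$
These identities do not require $n\ge8$.

Put $\xi=j_*x$. By (6.1) and (6.2), both $\langle\xi\rangle$ and $\partial_E\langle\xi\rangle$ vanish on $\ker\ell$. By Proposition 4.1,
$$\langle\xi\rangle=\ell^2R,\qquad R\text{ invariant},\qquad[x^2]=-2R\ \text{ on }\ker\ell.\tag{6.3}$$
We define
$$r=R(\theta)/P_2(\theta),\qquad y=x-re,\qquad\gamma=j_*y=\xi-rE^2.$$
Then $\gamma^2=E\cdot j_*(y^2)$, and (3.3) gives
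$$\langle\gamma\rangle=\ell^2(R-rP_2)+rP_1.\tag{6.4}$$

**Proposition 6.1.** *We have $\|\gamma_m\|=o(\lambda^{2m})$ as $m\to+\infty$, and $R=rP_2$.*

*Proof.* The sequence $\lambda^{-2m}\gamma_m$ is bounded. Let $\gamma^\sharp$ be a limit point. We check that it satisfies (5.3).

By (6.4), $\langle\gamma^\sharp\rangle=\ell_+^2(R-rP_2)$. The invariant polynomial $R-rP_2$ vanishes at $\theta$, so by Proposition 5.2(b) its differential does too. Hence $\gamma^\sharp\cdot\theta^{n-3}=0$.

Next, a form representing $\gamma$ lies between $\pm C\omega^2$, so
$$|\gamma_m\cdot G_i\cdot D_\epsilon^{n-3}|\le C\,H_m^2\cdot G_i\cdot D_\epsilon^{n-3}.$$
Divide by $\lambda^{2m}$ and use Proposition 5.2(a). This bounds $|\gamma^\sharp\cdot G_i\cdot D_\epsilon^{n-3}|$ by $C\,\theta_+^2\cdot G_i\cdot D_\epsilon^{n-3}$, which is at most $C\,G_i\cdot D_\epsilon^{n-1}$.

We now show that $(\gamma^\sharp)^2\cdot\theta^{n-4}\le0$. For $a+b=n-4$ we have
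$$\gamma_m^2\,\theta_+^a\theta_-^b=\lambda^{m(b-a)}\,\gamma^2\,\theta_+^a\theta_-^b.$$
By Proposition 4.1(a), $\theta_+^a\theta_-^b=0$ when $b-a>4$. So $(\gamma^\sharp)^2\cdot\theta^{n-4}$ is a positive multiple of $\gamma^2\theta_+^{k-4}\theta_-^k$.

The class $(E-\theta_+)\theta_+^{k-4}\theta_-^k\in H^{n-3,n-3}$ lies in a sum of eigenspaces of modulus at most $\lambda^{-4}$. By Proposition 4.1(a) it is zero. Hence
$$\gamma^2\,\theta_+^{k-4}\theta_-^k=\int_Ey^2\,\theta_+^{k-3}\theta_-^k.\tag{6.5}$$

Consider the quadratic form $z\mapsto\int_Ez^2\theta_+^{k-3}\theta_-^k$ on $N^1(E)$. It is a limit of Lorentzian forms by the Hodge index theorem, so it has at most one positive eigenvalue. It takes the value $\theta_+^k\theta_-^k>0$ on $\theta_+$.

The class $y$ is orthogonal to $\theta_+$ for this form. Indeed, on $\Pi$ we have $\langle\gamma\rangle=rP_1$, which is a multiple of $(\alpha\beta)^{k-1}$, so that $\gamma\,\theta_+^{k-2}\theta_-^k=0$. Therefore (6.5) is at most zero.

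Proposition 5.3 now gives $\gamma^\sharp|_U=0$, so the orbit of $\gamma^\sharp$ is $O(\lambda^{|m|})$ by Proposition 5.1(b). But $\gamma^\sharp$ lies in the sum of the eigenspaces of modulus $\lambda^2$. Hence $\gamma^\sharp=0$, and both assertions follow. $\square$

**Proposition 6.2.** *We have $0\le r\le2$, and $r=0$ only if $x=0$.*

*Proof.* Let $A$ be the pullback of an ample class on $Y'$. Since $[x]=0$, the Hodge index theorem on $Z$ gives $[x^2](A)\le0$, with equality only if $x=0$. By (6.3), $[x^2](A)=-2rP_2(A)$. By (4.2) and Proposition 1.2(c), we may choose $A$ with $P_2(A)>0$. So $r\ge0$, with equality only if $x=0$.

Choose $H$ so that $\Omega^1_Y\otimes H$ is globally generated. The relative cotangent bundle of the ruling of $E_m$ is a quotient of $\Omega^1_Y|_{E_m}$, so its sum with $H$ is nef on $E_m$. Since $c_1(T_{E/Z})=x-2e$, this gives
$$(\xi_m-2E_m^2)\cdot\theta^{n-2}\le E_m\cdot H\cdot\theta^{n-2}=O(\lambda^m).$$
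The left side is $(n-2)!$ times $(r-2)\ell_m(\theta)^2P_2(\theta)+2P_1(\theta)$. By (4.2), $r\le2$. $\square$

**Proposition 6.3.** *If $n\ge8$, then $x=0$.*

*Proof.* We compute $\gamma_m^2\cdot\theta^{n-4}$ exactly and compare it with Proposition 5.3.

Since $R=rP_2$, the number $r$ is rational, and $\langle\xi\rangle=r\ell^2P_2$. The derivative $\partial_E^3$ of this polynomial vanishes on $\ker\ell$, so (6.1) gives $[x\sigma_2]=0$. As $x^3=2x\sigma_2-\sigma_3$, we also get $[x^3]=0$.

Put $F=\langle j_*(y^2)\rangle$. On $\ker\ell$, formulas (6.1)–(6.3) give
$$\begin{aligned}
F&=(2r-r^2)[x]=0,\\
\partial_EF&=(2r-1)[x^2]-r^2[\sigma_2]=r(2-r)P_2,\\
\partial_E^2F&=-[x^3]+2r[x\sigma_2]-r^2[\sigma_3]=0.
\end{aligned}$$
So $F+r(2-r)\ell P_2$ is divisible by $\ell^3$. By Proposition 4.1, the quotient $Q$ is invariant. It is homogeneous of degree $n-6$. Since $\langle\gamma^2\rangle=\partial_EF$, applying $g^m$ gives
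$$\langle\gamma_m^2\rangle=r(2-r)(P_2-\ell_m^2P_3)-3\ell_m^2Q+\ell_m^3\,\partial_{E_m}Q.\tag{6.6}$$

Evaluate (6.6) at $\theta$, divide by $\lambda^{4m}$, and let $m\to+\infty$. The left side tends to zero by Proposition 6.1. The right side tends to
$$\tau^3\partial_{\theta_+}Q(\theta)=\tau^3(k-3)Q(\theta).$$
So $Q(\theta)=0$, and by Proposition 5.2(b) the differential of $Q$ at $\theta$ vanishes. Thus
$$\langle\gamma_m^2\rangle(\theta)=r(2-r)\big(P_2(\theta)-\ell_m(\theta)^2P_3(\theta)\big).\tag{6.7}$$
By Proposition 6.2, this is at most zero for large $m$.

On the other hand, $\langle\gamma_m\rangle=rP_1$ by (6.4). By Proposition 5.2(b),
$$\gamma_m\cdot\theta^{n-3}=s\,\theta^{n-1},\qquad s=(n-2)!\,rP_1(\theta)/\theta^n.$$
By (3.1) and (5.2), $\ell_+\,\partial_{G_i}P_1=\langle\theta_+G_i\rangle$. Since $\ell_+(D_\epsilon)\ge\tau$, we get
$$0\le\partial_{G_i}P_1(D_\epsilon)\le C\,G_i\cdot D_\epsilon^{n-1}.$$
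Hence $\gamma_m-s\theta^2$ satisfies (5.3), and Proposition 5.3 gives
$$\gamma_m^2\cdot\theta^{n-4}\ge s^2\theta^n.$$
Comparing this with (6.7), we find $s=0$. So $r=0$, and $x=0$ by Proposition 6.2. $\square$

## §7. The third Chern character

We keep the notation of §6, but now assume only that $n=2k\ge6$.

**Proposition 7.1.** *If $n\ge6$, then $x\ne0$.*

*Proof.* Suppose that $x=0$, so that $e^2=-c_2$ is pulled back from $Z$. The bundle $T_Y|_E$ has a filtration with quotients $T_{E/Z}$, $\rho^*T_Z$ and ${\cal O}_E(E)$. Thus the invariant class $s_3=6\,ch_3(T_Y)$ satisfies
$$s_3|_E=(-2e)^3+6\rho^*ch_3(T_Z)+e^3.$$
It follows that $s_3+7E^3$ restricts on $E$ to a class pulled back from $Z$. So the polynomials $\langle(s_3+7E^3)E\rangle$ and $\langle(s_3+7E^3)E^3\rangle$ vanish on $\ker\ell$.

Put $S=\langle s_3\rangle$. By (3.4),
$$\partial_ES=-21P_2,\qquad\partial_E^3S=105P_3\qquad\text{on }\ker\ell.\tag{7.1}$$
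The first identity and Proposition 4.1(b) give an invariant polynomial $W$ such that
$$\partial_{E_m}S=-21P_2+\ell_mW\qquad\text{for all }m.\tag{7.2}$$
We compute $\partial_EW$ on $\ker\ell$ in two ways.

First, apply $\partial_E^2$ to (7.2) with $m=0$. On $\ker\ell$ this gives $\partial_E^3S=21P_3-2\partial_EW$. By (7.1),
$$\partial_EW=-42P_3\qquad\text{on }\ker\ell.$$

Second, use $\partial_{E_1}\partial_{E_0}S=\partial_{E_0}\partial_{E_1}S$. By (7.2), (3.2) and the symmetry of $b$,
$$\ell_0\,(\partial_{E_1}W+21P_3)=\ell_1\,(\partial_{E_0}W+21P_3).$$
The forms $\ell_0$ and $\ell_1$ are coprime, so
$$\partial_EW=-21P_3\qquad\text{on }\ker\ell.$$

Therefore $\ell$ divides $P_3$. But $P_3$ is invariant, and it is nonzero because $k\ge3$. This contradicts Proposition 1.2(c). $\square$

When $n=4$ we have $P_3=0$, and the argument gives no contradiction.

*Proof of Theorems 1 and 2.* Let $f$ be strongly primitive with $\delta(f)>1$, and suppose that no iterate descends to $X_0$. Proposition 1.1 gives an automorphism $g$ which is birationally conjugate to an iterate of $f$. It is strongly primitive, and it has the same dynamical degrees as that iterate. So the results of §§2–7 apply.

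By Proposition 4.3, $n$ is even, and the dynamical degrees have the stated form. The number $\lambda=\delta(g)$ is an eigenvalue of an isometry of a Lorentzian lattice in $V$. So it is a unit whose other conjugates are $\lambda^{-1}$ and numbers of modulus 1, that is, a Salem number or a quadratic unit.

If $n\ge8$, Propositions 6.3 and 7.1 contradict each other. Hence $n\in\{2,4,6\}$. Since automorphisms of ${\bf P}^n$ have zero entropy, this proves Theorem 1.

Finally, let $n=6$. The center $Z$ has codimension 2 by Proposition 3.1. Suppose that $K_Z$ is numerically the restriction of a class on $Y'$. Then so is $x=K_Z-K_{Y'}|_Z$; say $x=B|_Z$. Differentiating the identity $[x]=0$ in the direction $\pi^*B$ gives $[x^2]=0$. The Hodge index theorem on $Z$ then gives $x=0$, which contradicts Proposition 7.1. This proves Theorem 2. $\square$

## References

[BC] T. Bayraktar and S. Cantat, Constraints on automorphism groups of higher dimensional manifolds, J. Math. Anal. Appl. 405 (2013), 209–213. arXiv:1212.3735

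[BK] E. Bedford and K. Kim, Periodicities in linear fractional recurrences: degree growth of birational surface maps, Michigan Math. J. 54 (2006), 647–670.

[BT] E. Bedford and T. T. Truong, Degree complexity of matrix inversion. arXiv:0907.3319

[Bo] S. Boucksom, Divisorial Zariski decompositions on compact complex manifolds, Ann. Sci. École Norm. Sup. 37 (2004), 45–76.

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun and T. Peternell, The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013), 201–248.

[D] P. Deligne, Théorie de Hodge III, Publ. Math. IHÉS 44 (1974), 5–77.

[DS] T.-C. Dinh and N. Sibony, Groupes commutatifs d'automorphismes d'une variété kählérienne compacte, Duke Math. J. 123 (2004), 311–328.

[Ko] J. Kollár, Rational Curves on Algebraic Varieties, Springer, 1996.

[L] J. Lesieutre, Some constraints on positive entropy automorphisms of smooth threefolds, Ann. Sci. École Norm. Sup. 51 (2018), 1507–1547. arXiv:1503.07834

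[M] C. McMullen, Dynamics on blowups of the projective plane, Publ. Math. IHÉS 105 (2007), 49–89.

[O] K. Oguiso, Pisot units, Salem numbers and higher dimensional projective manifolds with primitive automorphisms of positive entropy. arXiv:1608.03122

[OT] K. Oguiso and T. T. Truong, Explicit examples of rational and Calabi–Yau threefolds with primitive automorphisms of positive entropy, J. Math. Sci. Univ. Tokyo 22 (2015), 361–385.

[T1] T. T. Truong, On automorphisms of blowups of ${\bf P}^3$. arXiv:1202.4224

[T2] T. T. Truong, On automorphisms of blowups of projective manifolds. arXiv:1301.4957
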